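\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\w}{{\bf w}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Spec}{\mathop{\rm Spec}\nolimits}
\newcommand{\nd}{\noindent}

\begin{document}

\title{Initial forms of coordinates in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for all positive integer weights, the zero sets of the
initial forms of the coordinates of $\C[x,y,z]$: they are the weighted
cones whose complement is a cylinder. We also determine which of them
come from tame coordinates. As an application, we classify the
indeterminacy loci of the polynomial automorphisms of $\C^3$, and those
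of the tame automorphisms.
\end{abstract}

\section{Introduction}\label{sect:intro}

Let $A=\C[x_1,\ldots,x_n]$ be a polynomial ring. When $n=3$, we also
write $x,y,z$ for the variables. We identify an automorphism of $A$ with
the tuple $(f_1,\ldots,f_n)$ of the images of the variables, and call
each $f_i$ a {\it coordinate}. An automorphism is {\it elementary} if it
fixes all the variables but one, and {\it tame} if it is a product of
elementary automorphisms. The components of tame automorphisms are the
{\it tame coordinates}. A {\it stable coordinate} is an element of $A$
which becomes a coordinate after some variables are adjoined.

Fix a tuple $\w=(w_1,\ldots,w_n)$ of positive integers, and grade $A$ by
giving $x_i$ the degree $w_i$. Unless otherwise stated, ``$\deg$'' and
``homogeneous'' refer to this grading. The {\it initial form} $f^{\w}$ of
$f\neq 0$ is its homogeneous component of highest degree. We denote the
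zero set of $p\in A$ in $\C^n$ by $V(p)$. Thus, $V(f^{\w})$ is the cone
over the part at infinity of the fibers of $f$.

Most of what is known about degrees of automorphisms rests on information
about the initial forms of coordinates. For $n=2$, this information is
complete: by the theorem of Jung~\cite{Jung} and van der
Kulk~\cite{Kulk}, these forms are the powers of the homogeneous
coordinates. For general $n$, Hadas~\cite{Hadas} showed that the initial
form of a coordinate is never a monomial involving all the variables.
Derksen, Hadas and Makar-Limanov~\cite{DHM} explained this by the fact
that it is killed by a nonzero locally nilpotent derivation.
Kuroda~\cite{stbinv} extended these results to stable coordinates, and
derived from them his restrictions on the weighted multidegrees of
automorphisms~\cite{mdeg}. Bonnet and V\'en\'ereau~\cite{BV} used locally
nilpotent derivations to study the relations among the initial forms of
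the components of an automorphism.

These conditions are necessary, but not sufficient. For instance,
$xz-y^2$ is killed by $x\partial_y+2y\partial_z$, and we shall see that
none of its powers is the initial form of a coordinate of $\C[x,y,z]$.
The aim of this paper is to give necessary and sufficient conditions
when $n=3$.

We call a nonconstant $p\in A$ {\it cylindrical} if $A[1/p]$ is a
polynomial ring in one variable over a subring, i.e., if
$\C^n\setminus V(p)$ is the product of a variety and the affine line.

\begin{thm}\label{thm:main}
Assume that $n=3$, and let $p\in A$ be homogeneous and nonconstant.
Then, $V(p)=V(f^{\w})$ holds for some coordinate $f$ if and only if $p$
is cylindrical.
\end{thm}

Cylinders in cones correspond to homogeneous locally nilpotent
derivations (cf.~\cite{KPZ}). For pairwise coprime weights, these are
described by the work of Daigle and Russell~\cite{DR} on affine rulings
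of weighted projective planes. We do not use that description.

Our second theorem is the corresponding result for tame coordinates.

\begin{thm}\label{thm:tame}
Assume that $n=3$, and let $p\in A$ be homogeneous and nonconstant.
Then, the following conditions are equivalent$:$

\nd{\rm (a)} $V(p)=V(f^{\w})$ for some tame coordinate $f$.

\nd{\rm (b)} $p$ is cylindrical, and some nonzero homogeneous locally
nilpotent derivation of $A$ kills both $p$ and a coordinate.

\nd{\rm (c)} There is an automorphism $(u_1,u_2,u_3)$ with homogeneous
components for which one of the following holds$:$

{\rm (c1)} $p$ belongs to $\C[u_1,u_2]$$;$

{\rm (c2)} $u_1$ divides $p$, and $p$ belongs to $\C[u_1^{\pm1},P]$ for
some homogeneous elements $P$ and $Q$ with
$A[1/u_1]=\C[u_1^{\pm1},P,Q]$.
\end{thm}

For $\w=(1,1,1)$, condition (c) says that the curve $p=0$ in $\PP^2$ is
the union of a line $\ell$ and finitely many fibers (possibly none) of a
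coordinate of the affine plane $\PP^2\setminus\ell$. In particular, the
leading form of a tame coordinate always has a linear factor.

Here are three examples with $\w=(1,1,1)$. Put $q_1=xz-y^2$. The surface
$q_1=1$ has the homotopy type of a $2$-sphere, so $q_1$ is not
cylindrical. Next, the form $xq_1$ satisfies (c2). It is the leading form
of the wild coordinate $y+xq_1$ of Nagata, and the same curve at infinity
occurs for a tame coordinate. Finally, following
Freudenburg~\cite{Fr98}, put
$$
q_2=zq_1^2+2x^2yq_1+x^5\quad\text{and}\quad r=yq_1+x^3.
$$
Since $xq_2=r^2+q_1^3$, we have
$A[1/q_1q_2]=\C[q_1^{\pm1},q_2^{\pm1},r]$. Comparing units, we see that
$q_2$ is irreducible. Hence, the union of the conic $q_1=0$ and the
quintic $q_2=0$ is the curve at infinity of a coordinate, and every such
coordinate is wild. The existence of wild automorphisms and wild
coordinates is due to Shestakov and Umirbaev~\cite{SU} and to Umirbaev
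and Yu~\cite{UY}. Our proofs are independent of their theory.

Let $F$ be an automorphism of $\C[x,y,z]$ whose components have maximal
total degree $d\geq2$. The {\it indeterminacy locus} $Z(F)\subset\PP^2$
is the set of common zeros of the degree $d$ parts of the components. It
is the set where the extension of $F$ to $\PP^3$ is not defined. In two
variables, the analogous set is always a single point.

\begin{cor}\label{cor:indet}
Let $Z$ be a subset of $\PP^2$.

\nd{\rm (i)} $Z$ is the indeterminacy locus of a non-affine automorphism
of $\C[x,y,z]$ if and only if it is a point or a curve with a cylindrical
equation.

\nd{\rm (ii)} $Z$ is the indeterminacy locus of a non-affine tame
automorphism if and only if it is a point, or the union of a line $\ell$
and finitely many fibers of a coordinate of $\PP^2\setminus\ell$.
\end{cor}

The obstruction behind these results is topological, and exists in every
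dimension.

\begin{thm}\label{thm:homology}
Assume that $n\geq2$, and let $f$ be a stable coordinate of $A$. Then,
the hypersurface $Y=\{f^{\w}=1\}$ satisfies $H_{n-1}(Y;M)=0$ for every
abelian group $M$.
\end{thm}

This contains the result of Hadas quoted above, since $Y$ is a union of
tori when $f^{\w}$ is a monomial involving all the variables. The proof
is a Morse-theoretic semicontinuity argument of the kind used by Siersma
and Tib\u{a}r~\cite{ST} for deformations of polynomials.

Our theorems classify the zero sets of initial forms. They do not
determine all the multiplicities that the prime factors can have,
although Propositions~\ref{prop:exist} and \ref{prop:tame} realize many
of them. Nor do they give a list of all multidegrees.

The paper has two parts. In the first (Sections~\ref{sect:lnd} through
\ref{sect:main}), we prove Theorems~\ref{thm:homology} and
\ref{thm:main}. In the second (Sections~\ref{sect:nec} and
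\ref{sect:constr}), we prove Theorem~\ref{thm:tame}.
Corollary~\ref{cor:indet} is deduced in Section~\ref{sect:indet}.

\section{Locally nilpotent derivations}\label{sect:lnd}

We collect some standard facts, for which we refer to \cite{Frbook}. Let
$D\neq0$ be a locally nilpotent derivation of an affine $\C$-domain $R$.
Then, $\ker D$ is factorially closed and algebraically closed in $R$,
and $R$ has transcendence degree one over it. The ideal $D(R)\cap\ker D$
of $\ker D$ is nonzero. An element $s$ with $Ds=1$ is called a
{\it slice}. If a slice $s$ exists, then $R$ is the polynomial ring
$(\ker D)[s]$.

Now, let $R=A$. We call $D$ {\it irreducible} if $Dx_1,\ldots,Dx_n$ have
no common factor. Dividing $D$ by their greatest common divisor gives an
irreducible locally nilpotent derivation with the same kernel, which is
homogeneous if $D$ is. The highest homogeneous component $D^{\w}$ of $D$
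is again locally nilpotent, and kills $f^{\w}$ for each nonzero
$f\in\ker D$ (cf.~\cite{DHM}).

We denote by $I(D)$ the radical of the ideal $D(A)\cap\ker D$ of
$\ker D$. A nonzero $p\in\ker D$ belongs to $I(D)$ if and only if $D$ has
a slice in $A[1/p]$. Hence, the nonconstant elements of $I(D)$ are
cylindrical. Conversely, suppose that $A[1/p]$ is a polynomial ring
$R_0[s]$. Then, $p$ lies in $R_0$ because it is a unit. For large $m$,
the derivation $p^m\partial/\partial s$ preserves $A$. Taking its highest
component, we see that every homogeneous cylindrical polynomial is killed
by an irreducible homogeneous locally nilpotent derivation.

We also use the following three theorems.

\smallskip

\nd(Rentschler~\cite{Ren}) Let $K$ be a field of characteristic zero.
Every nonzero locally nilpotent $K$-derivation of $K[y,z]$ has the form
$a\,\partial/\partial Q$, where $K[y,z]=K[P,Q]$ and $a\in K[P]$.

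\smallskip

\nd(Miyanishi~\cite{Miy}) The kernel of a nonzero locally nilpotent
derivation of $\C[x,y,z]$ is a polynomial ring $\C[b_1,b_2]$.

\smallskip

\nd(Kaliman~\cite{Kal}) An element of $\C[x,y,z]$ whose general fibers
are isomorphic to $\C^2$ is a coordinate.

\smallskip

If the derivation in Miyanishi's theorem is homogeneous, then its kernel
is positively graded, and we always take $b_1$ and $b_2$ homogeneous.

Finally, if nonconstant homogeneous $g,h\in A$ are algebraically
dependent, then $g^a=\lambda h^b$ for some coprime $a,b\geq1$ and
$\lambda\in\C^{\times}$. Indeed, their irreducible relation is weighted
homogeneous.

\section{Homology of the fibers}\label{sect:homology}

If $p$ is homogeneous and nonconstant, then the hypersurface $p=1$ is
smooth by Euler's formula. Moreover, no nonzero homogeneous polynomial is
divisible by $p-1$.

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
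Put $d=\deg f$ and
$$
f_t=t^df(t^{-w_1}x_1,\ldots,t^{-w_n}x_n).
$$
This is a polynomial in $t,x_1,\ldots,x_n$ with $f_0=f^{\w}$. Let $Y_t$
be the hypersurface $f_t=1$, and $Y_t^{\rho}$ its intersection with the
closed ball of radius $\rho$ about the origin. For $t\neq0$, the
hypersurface $Y_t$ is isomorphic to a fiber of $f$. Its product with some
affine space is an affine space, so it is smooth and contractible.

Every homology class of $Y=Y_0$ comes from $Y_0^{\rho}$ for some $\rho$
such that the sphere of radius $\rho$ is transversal to $Y_0$. Fix such a
$\rho$. By Ehresmann's theorem for compact manifolds with boundary,
$Y_0^{\rho}$ is diffeomorphic to $Y_t^{\rho}$ for all small $t$, and the
sphere remains transversal to $Y_t$. Fix such a $t\neq0$.

Moving the center of the ball slightly does not change the diffeomorphism
type of $Y_t^{\rho}$. So we may assume that the squared distance from the
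center is a Morse function on $Y_t$. By Andreotti and Frankel~\cite{AF},
its critical points have index at most $\dim_{\C}Y_t=n-1$ (see also
\cite[Sections 6 and 7]{Milnor}). Up to homotopy, $Y_t$ is thus obtained
from $Y_t^{\rho}$ by attaching cells of dimension at most $n-1$. Hence,
$H_n(Y_t,Y_t^{\rho};M)=0$, and $H_{n-1}(Y_t^{\rho};M)$ injects into
$H_{n-1}(Y_t;M)=0$. Therefore, $H_{n-1}(Y_0^{\rho};M)=0$.
\end{proof}

In three variables, this vanishing produces a slice. We need finite
coefficients in order to detect multiple fibers.

\begin{prop}\label{prop:slice}
Assume that $n=3$. Let $D$ be an irreducible homogeneous locally
nilpotent derivation of $A$, let $p\in\ker D$ be homogeneous and
nonconstant, and put $Y=\{p=1\}$. Then, the following conditions are
equivalent$:$

\nd{\rm (i)} $p$ belongs to $I(D)$.

\nd{\rm (ii)} $p$ is cylindrical.

\nd{\rm (iii)} $H_2(Y;\Z/l\Z)=0$ for every prime number $l$.
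\end{prop}

\begin{proof}
We know that (i) implies (ii). If $A[1/p]=R_0[s]$, then
$A/(p-1)=(R_0/(p-1))[s]$. So $Y$ is the product of an affine curve and a
line, and (iii) holds.

Assume (iii). The zero locus of $D$ in $\C^3$ has dimension at most one,
and is stable under the $\C^{\times}$-action defined by $\w$. Hence, it
meets $Y$ in a finite set.

Let $Y'=\Spec R$ be a connected component of $Y$. Then, $D$ induces a
nonzero locally nilpotent derivation of $R$. Its kernel $R_0$ is normal
of transcendence degree one, and is finitely generated by Zariski's
finiteness theorem (cf.~\cite{Frbook}). Thus, we have a morphism $\pi$
from $Y'$ to the smooth curve $C=\Spec R_0$. Put $J=D(R)\cap R_0$.
Inverting a nonzero element of $J$, we obtain a dense open set
$C_0\subset C$ such that $Y'_0:=\pi^{-1}(C_0)$ is isomorphic to
$C_0\times\C$ over $C_0$.

We claim that every nonempty fiber of $\pi$ is irreducible and reduced.
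Let $E_1,\ldots,E_k$ be the irreducible components of $Y'\setminus Y'_0$.
Put $c_j=\pi(E_j)$, and let $m_j$ be the multiplicity of the curve $E_j$
in its fiber. Take a small disc $\Delta_j$ transversal to $E_j$ at a
general point. The classes of these discs in $H_2(Y',Y'_0;\Z/l\Z)$ are
linearly independent, because the intersection number of $\Delta_i$ and
$E_j$ is $\delta_{ij}$. By (iii), their boundaries are linearly
independent in
$$
H_1(Y'_0;\Z/l\Z)=H_1(C_0;\Z/l\Z).
$$
The boundary of $\Delta_j$ corresponds to $m_j$ times a small loop around
$c_j$. Hence, $l$ does not divide $m_j$, and the points $c_j$ are
distinct. Since $l$ is arbitrary, the claim follows.

Next, we show that $J=R_0$. Suppose that $J$ vanishes at $c\in C$. Let
$O$ be the local ring of $C$ at $c$, with parameter $t$, and put
$R_c=R\otimes_{R_0}O$. Choose $r\in R_c$ such that $Dr=t^e$ with $e$
minimal. Then, $e\geq1$. By the claim, $R_c/tR_c$ is either zero or an
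affine domain of dimension one. In the latter case, $D$ induces on it a
nonzero derivation, because $D$ has only finitely many zeros on $Y$. The
kernel of this derivation is $\C$. In both cases, $r-\lambda$ belongs to
$tR_c$ for some $\lambda\in\C$. Then, $(r-\lambda)/t$ contradicts the
minimality of $e$.

Thus, $D$ has a slice on every component of $Y$, so there exists $s\in A$
with $Ds\equiv1\pmod{p-1}$. Put $d=\deg p$. Since $A/(p-1)$ is graded by
$\Z/d\Z$, we may assume that all the homogeneous components of $s$ have
degree congruent to $-\deg D$ modulo $d$. Multiplying them by suitable
powers of $p$, we may assume that $s$ is homogeneous. Then, $Ds$ has
degree $md$ for some $m\geq0$. The polynomial $Ds-p^m$ is homogeneous and
divisible by $p-1$, and hence is zero. This proves (i).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:main}

From now on, we assume that $n=3$.

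Let $(f,g,h)$ be an automorphism. Then, $f^{\w}$ is killed by
$(\partial/\partial h)^{\w}$, and hence by an irreducible homogeneous
locally nilpotent derivation. By Theorem~\ref{thm:homology} and
Proposition~\ref{prop:slice}, $f^{\w}$ is cylindrical. This property
depends only on $V(f^{\w})$, so the ``only if'' part is proved.

For the converse, let $p$ be homogeneous and cylindrical. Take an
irreducible homogeneous locally nilpotent derivation $D$ with $Dp=0$, and
write $B=\ker D=\C[b_1,b_2]$. By Proposition~\ref{prop:slice}, we have
\begin{equation}\label{eq:cyl}
A[1/p]=B[1/p][s]\quad\text{with}\quad Ds=1.
\end{equation}
Let $\pi=(b_1,b_2):\C^3\to\C^2$, and let $U\subset\C^2$ be the open set
$p\neq0$. The fibers of $\pi$ over $U$ are affine lines.

\begin{lem}\label{lem:point}
The equations $b_1=b_2=0$ define a single point of the weighted
projective plane $\PP(\w)$.
\end{lem}

\begin{proof}
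Since $B$ is factorially closed, $b_1$ and $b_2$ are non-associate primes
of $A$. So they define a nonempty finite set $\Sigma\subset\PP(\w)$. Take
$a\in U$. The closure of its orbit $\C^{\times}a$ is
$\C^{\times}a\cup\{0\}$, and is defined by a homogeneous $q\in B$. The
curve $q=0$ in $\PP(\w)$ is the disjoint union of $\Sigma$ and the image
of the affine line $\pi^{-1}(a)$. The morphism from this line to
$\PP(\w)$ extends to $\PP^1$. The image of the extension is closed, and
hence contains $\Sigma$. Therefore, $\Sigma$ consists of the image of the
point at infinity.
\end{proof}

The following proposition completes the proof of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:exist}
There exist $\nu\geq1$ and a divisor $c$ of a power of $p$ such that
$cp^{\nu m}$ is the initial form of a coordinate for all large $m$.
\end{prop}

\begin{proof}
Choose a variable $x_i$ which does not vanish at the point of
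Lemma~\ref{lem:point}. Then, $b_1,b_2,x_i$ is a homogeneous system of
parameters of $A$. Hence, $A$ is free of some finite rank $\nu$ over
$\C[b_1,b_2,x_i]$. For every $a\in U$, the coordinate ring $\C[s]$ of
$\pi^{-1}(a)$ is therefore free of rank $\nu$ over $\C[x_i]$. This means
that $x_i$ has degree exactly $\nu$ in $s$ on each of these fibers.

So, in (\ref{eq:cyl}), the element $x_i$ is a polynomial of degree $\nu$
in $s$ whose leading coefficient $c=D^{\nu}x_i/\nu!\in B$ is a unit of
$B[1/p]$. Consider the coordinate
$$
\exp(p^mD)(x_i)=\sum_{j=0}^{\nu}\frac{p^{mj}D^jx_i}{j!}.
$$
Its $j$-th term is homogeneous of degree $w_i+j(m\deg p+\deg D)$. For
large $m$, its initial form is thus $cp^{\nu m}$.
\end{proof}

\section{Initial forms of tame coordinates}\label{sect:nec}

In this section, we prove the implications
(a) $\Rightarrow$ (b) $\Rightarrow$ (c) of Theorem~\ref{thm:tame}.

\begin{lem}\label{lem:unique}
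Let $p$ be homogeneous and cylindrical. If $p$ is killed by two nonzero
homogeneous locally nilpotent derivations with different kernels, then
$p$ is a power of a coordinate.
\end{lem}

\begin{proof}
Let $D$ and $D'$ be the two derivations, which we may assume irreducible.
The prime factors of $p$ lie in both kernels. Two non-associate
homogeneous primes are algebraically independent. If $p$ had two such
factors, both kernels would be the algebraic closure in $A$ of the ring
they generate. Hence, $p$ is a power of a prime $q$, which is also
cylindrical.

Write $\ker D=\C[b_1,b_2]$. The polynomial $q-1$ is irreducible, because
its initial form is. By Proposition~\ref{prop:slice}, the surface
$Y=\{q=1\}$ is isomorphic to $C\times\C$, where $C$ is the smooth
irreducible curve $q=1$ in $\Spec\C[b_1,b_2]$.

Since the kernels differ, $D'b_j\neq0$ for some $j$. Being homogeneous,
$D'b_j$ does not vanish identically on $Y$. So some orbit of $\exp(tD')$
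in $Y$ dominates $C$. This forces $C\cong\C$, and hence $Y\cong\C^2$. All
the fibers $q=\lambda$ with $\lambda\neq0$ are isomorphic to $Y$. By
Kaliman's theorem, $q$ is a coordinate.
\end{proof}

\begin{prop}\label{prop:propagate}
Let $f$ be a tame coordinate. Then, every nonzero homogeneous locally
nilpotent derivation which kills $f^{\w}$ kills a coordinate.
\end{prop}

\begin{proof}
Call a coordinate $g$ {\it good} if {\it some} nonzero homogeneous
locally nilpotent derivation $D'$ kills both $g^{\w}$ and a coordinate.
In that case, {\it every} nonzero homogeneous locally nilpotent
derivation $D$ which kills $g^{\w}$ kills a coordinate. This is clear if
$\ker D=\ker D'$. Otherwise, $g^{\w}$ is a power of a coordinate by
Theorem~\ref{thm:main} and Lemma~\ref{lem:unique}, and this coordinate
lies in the factorially closed ring $\ker D$.

It remains to show that tame coordinates are good. Let $(f,g,h)$ be an
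automorphism in which $g$ is good. The derivation
$(\partial/\partial h)^{\w}$ kills $f^{\w}$ and $g^{\w}$. By the
preceding paragraph, it also kills a coordinate. Hence, $f$ is good. Now,
the variables are good, and every tame automorphism is reached from
$(x,y,z)$ through automorphisms which differ in one component at a time.
The assertion follows by induction.
\end{proof}

Assume (a). Then, $p$ is cylindrical by Theorem~\ref{thm:main}. A locally
nilpotent derivation which kills $f^{\w}$ kills its prime factors, and
hence $p$. So Proposition~\ref{prop:propagate} gives (b).

Next, assume (b). We may take the derivation $D$ in (b) to be
irreducible. Write $\ker D=\C[b_1,b_2]$. Since a coordinate has a nonzero
linear part, so does one of the generators, say $b_1$. If the monomial
$x_i$ occurs in $b_1$, then no other monomial of $b_1$ involves $x_i$,
because the weights are positive. Hence, $b_1$ and the two other
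variables form an automorphism with homogeneous components. After this
change of variables, we may assume that $b_1=x$. Put $P=b_2$.

The elements $Dy$ and $Dz$ are coprime in $A$, and hence in $\C(x)[y,z]$.
By Rentschler's theorem, $D$ has a slice in $\C(x)[y,z]$. Clearing
denominators and taking a homogeneous component, we find a homogeneous
$Q\in A$ with $DQ=x^e$. Choose $Q$ so that $e\geq0$ is minimal. Then,
$A[1/x]=\C[x^{\pm1},P,Q]$ and $p\in\C[x,P]$. If $x$ divides $p$, this
gives (c2).

Assume that $x$ does not divide $p$. We show that $e=0$, which gives
$A=\C[x,P,Q]$ and hence (c1). Suppose that $e\geq1$. By
Proposition~\ref{prop:slice}, we have $Dr=p^m$ for some homogeneous
$r\in A$ and $m\geq1$. Then, $p^mQ-x^er$ is a homogeneous element of
$\C[x,P]$. Reducing modulo $x$, we obtain
$$
\alpha P^iQ\equiv\beta P^j\pmod{xA},
$$
where $\alpha\in\C^{\times}$, $\beta\in\C$ and $i,j\geq0$. Note that
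$P\notin xA$. If $\beta\neq0$, then $j>i$ since $\deg Q>0$. Thus, in any
case, $Q-b$ lies in $xA$ for some $b\in\C[P]$ which is zero or
homogeneous of the same degree as $Q$. Then, $(Q-b)/x$ contradicts the
minimality of $e$.

\section{Construction of tame coordinates}\label{sect:constr}

The goal of this section is to prove that (c) implies (a). An
automorphism with homogeneous components is tame by
\cite[Theorems 3.3 and 3.4]{mdeg}. So we may assume that
$(u_1,u_2,u_3)=(x,y,z)$. In case (c1), we take $f=z+p^m$ with $m$ large.

To treat (c2), put $L=\C[x^{\pm1}]$ and $A'=L[y,z]$. We call $(P,Q)$ a
{\it homogeneous pair} if $P$ and $Q$ are homogeneous and $A'=L[P,Q]$. It
suffices to prove the following proposition.

\begin{prop}\label{prop:tame}
Let $(P,Q)$ be a homogeneous pair, and $p$ a nonzero homogeneous element
of $L[P]$. Then, $x^Np$ is the initial form of a tame coordinate of $A$
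for all large $N$.
\end{prop}

The pair $(P,Q)$ is obtained from $(y,z)$ by elementary operations over
$L$, which involve division by $x$. We imitate such an operation inside
$A$ by means of a truncated binomial series. This device appears in
constructions of tame automorphisms by Zygad\l o~\cite{Zyg},
Kuroda~\cite{typeI}, and Edo and Poloni~\cite{EP}. The point here is to
arrange that it can be repeated indefinitely.

Let $\Lambda$ be the ring of formal sums $\sum_{d\leq d_0}a_d$, where
$a_d\in A'$ is homogeneous of degree $d$. Degrees and initial forms
extend to $\Lambda$, and $\Lambda$ is complete for the topology in which
elements of very negative degree are small. An element whose initial form
is $\lambda x^j$ with $\lambda\in\C^{\times}$ is a unit of $\Lambda$. If
$\deg\epsilon<0$, rational powers of $1+\epsilon$ are defined by the
binomial series.

For a subalgebra $R$ of $\Lambda$, let $R^{\w}$ be the span of the
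initial forms of its elements. It is a graded subalgebra of $A'$, and
each of its nonzero homogeneous elements is the initial form of an
element of $R$. Passing to the closure of $R$ does not change $R^{\w}$.

Suppose that $R$ is closed and contains $f^{\pm1}$, where $f^{\w}=x^m$
with $m\geq1$. We make two remarks.

\smallskip

\nd(R1) If $u\in R$ and $u^{\w}=\lambda x^j$ with
$\lambda\in\C^{\times}$, then $u$ is a unit of $R$. Indeed,
$u^mf^{-j}=\lambda^m(1+\epsilon)$ with $\epsilon\in R$ of negative
degree.

\smallskip

\nd(R2) If $x\in R^{\w}$, then $R$ contains an element $\tau$ with
$\tau^{\w}=x$ and $\tau^m=f$. Indeed, take $u\in R$ with $u^{\w}=x$, and
put $\tau=u(f/u^m)^{1/m}$.

\smallskip

The first lemma is a variant of Krasner's lemma.

\begin{lem}\label{lem:krasner}
Let $\tau\in\Lambda$ satisfy $\tau^{\w}=x$, and let $m\geq2$. Let
$S=\sum_{j\in E}\lambda_j\tau^j$ with $\lambda_j\in\C^{\times}$, where
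$E\subset\Z$ is finite and $E\cup\{m\}$ has greatest common divisor one.
Let $\eta\in\Lambda$ satisfy $\deg\eta<\deg\tau^j$ for all $j\in E$.
Then, the closure $R$ of $\C[\tau^{\pm m},S+\eta]$ contains $\tau^{\pm1}$
and $\eta$.
\end{lem}

\begin{proof}
The ring $R$ contains the field $K=\C((\tau^{-m}))$, of which
$\C((\tau^{-1}))$ is a cyclic extension of degree $m$. The conjugates of
$S$ are $S_{\zeta}=\sum_j\lambda_j\zeta^j\tau^j$, where $\zeta^m=1$. For
$\zeta\neq1$, the difference $S-S_{\zeta}$ is nonzero, and its initial
form is a constant multiple of $x^j$ for some $j\in E$. In particular,
$K[S]=\C((\tau^{-1}))$. So it suffices to show that $S$ belongs to $R$.

We apply Newton's method to $\mu(T)=\prod_{\zeta}(T-S_{\zeta})\in K[T]$.
Suppose that $S+\theta\in R$, where $\theta\neq0$ and
$\deg\theta\leq\deg\eta$. For $\zeta\neq1$, the element
$a_{\zeta}=S-S_{\zeta}+\theta$ has the same initial form as
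$S-S_{\zeta}$. Hence, $\epsilon=\theta\sum_{\zeta\neq1}a_{\zeta}^{-1}$
has negative degree. We have
$$
\mu(S+\theta)=\theta\prod_{\zeta\neq1}a_{\zeta}
\quad\text{and}\quad
\mu'(S+\theta)=(1+\epsilon)\prod_{\zeta\neq1}a_{\zeta}.
$$
The second element is a unit of $R$ by (R1). Thus, $R$ contains
$$
S+\theta-\frac{\mu(S+\theta)}{\mu'(S+\theta)}
=S+\frac{\theta\epsilon}{1+\epsilon},
$$
in which the last term has smaller degree than $\theta$. Starting from
$\theta=\eta$ and repeating this step, we conclude that $S$ lies in the
closed ring $R$.
\end{proof}

The next lemma removes denominators, at the cost of adding a function of
one element.

\begin{lem}\label{lem:binomial}
Let $f,g\in A\setminus\{0\}$, where $f^{\w}=x^m$ with $m\geq1$. Let
$T\in\C[f^{\pm1},g]$ and $d\in\Z$. Then, for all large $N$, there exist
$H\in\C[f,g]$ and a Laurent polynomial $S_0$ over $\C$ such that
$$
\deg\bigl(H-T-S_0(\sigma)\bigr)<d,
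\quad\text{where}\quad\sigma=f(1+g/f^N)^{1/N}.
$$
\end{lem}

\begin{proof}
By linearity, we may assume that $T=g^if^{-r}$ with $i\geq0$ and
$r\geq1$. Take $N>r$ with $N\deg f>\deg g$. Then, we have
$$
\sigma^{iN-r}=\sum_{l\geq0}\binom{i-r/N}{l}g^lf^{(i-l)N-r}.
$$
The terms with $l<i$ belong to $\C[f,g]$. The term with $l=i$ is a
nonzero constant multiple of $T$, since $r/N$ is not an integer. The
remaining terms have degree at most $(i+1)\deg g-(N+r)\deg f$, which is
less than $d$ for large $N$.
\end{proof}

We call a homogeneous element $P$ of $A'$ {\it accessible} if there
exists a tame automorphism $(f,g,h)$ of $A$ such that
\begin{equation}\label{eq:access}
f^{\w}=x^m\ \text{ for some }m\geq2,
\quad\text{and}\quad
L[P]\subset\C[f^{\pm1},g]^{\w}.
\end{equation}
For example, $y$ is accessible, as we see from $(x^m+y,x,z)$ with $m$
large.

\begin{lem}\label{lem:step}
Let $(P,Q)$ be a homogeneous pair. If $P$ is accessible, then so is $Q$.
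\end{lem}

\begin{proof}
Take a tame automorphism $(f,g,h)$ satisfying (\ref{eq:access}), and put
$R=\C[f^{\pm1},g]$.

First, we find $T_0\in R$ such that
\begin{equation}\label{eq:Q}
(h+T_0)^{\w}=\lambda x^kQ
\quad\text{for some }\lambda\in\C^{\times}\text{ and }k\in\Z.
\end{equation}
The derivation $\partial=\partial/\partial h$ of $A$ is a finite sum of
homogeneous derivations, so it extends to $A'$ and to $\Lambda$. It kills
$R$. Hence, $\partial^{\w}$ kills $R^{\w}\supset L[P]$, and
$\partial^{\w}=a\,\partial/\partial Q$ on $A'=L[P,Q]$ for some
$a\in A'\setminus\{0\}$. For every $T\in R$, we have $\partial(h+T)=1$,
and so $\deg(h+T)\geq-\deg\partial^{\w}$.

Choose $T_0\in R$ for which this degree is minimal, and put
$v=(h+T_0)^{\w}$. By minimality, $v$ does not belong to $L[P]$. Thus,
$\partial^{\w}v$ is nonzero, and so it is the initial form of
$\partial(h+T_0)=1$. It follows that $\partial v/\partial Q$ is a unit of
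$A'$. Hence, $v=\lambda x^kQ+v_0$ with $v_0\in L[P]$ homogeneous. If
$v_0\neq0$, we subtract from $T_0$ an element of $R$ with initial form
$v_0$. This gives (\ref{eq:Q}).

Put $\eta_0=h+T_0$ and $d=\deg\eta_0$. By (R2), the closure of $R$
contains an element $\tau$ with $\tau^{\w}=x$ and $\tau^m=f$. Choose an
integer $j>0$ with $j\equiv1\pmod m$ and $\deg\tau^j>d$. Then, choose
$T\in R$ with $\deg(T-T_0-\tau^j)<d$.

Let $N>j$ be a large prime number, and take $H$, $S_0$ and $\sigma$ as in
Lemma~\ref{lem:binomial}. Define
$$
f_1=g+f^N,\qquad g_1=h+H,\qquad\tau_1=\tau(1+g/f^N)^{1/(mN)}.
$$
Since $H\in\C[f,g]$, the automorphism $(f_1,g_1,f)$ is tame. We have
$\tau_1^{\w}=x$, $\tau_1^m=\sigma$ and $\tau_1^{mN}=f_1$. For large $N$,
we also have $\deg(\tau_1^j-\tau^j)<d$. Therefore,
$$
g_1=\tau_1^j+S_0(\tau_1^m)+\eta_0+(\text{terms of degree less than }d).
$$

Let $S$ be the sum of $\tau_1^j$ and those terms of $S_0(\tau_1^m)$ whose
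degree exceeds $d$. The term $\tau_1^j$ is not canceled in $S$, because
$m$ does not divide $j$. Moreover, $j$ is prime to $mN$. The element
$\eta=g_1-S$ has degree $d$, and its initial form belongs to
$\lambda x^kQ+L$. By Lemma~\ref{lem:krasner}, applied to $\tau_1$ and
$mN$, the closure of $\C[f_1^{\pm1},g_1]$ contains $\tau_1^{\pm1}$ and
$\eta$. Hence, $\C[f_1^{\pm1},g_1]^{\w}$ contains $L[\eta^{\w}]=L[Q]$.
Since $f_1^{\w}=x^{mN}$, this shows that $Q$ is accessible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
We first show that both members of every homogeneous pair $(P,Q)$ are
accessible. By Lemma~\ref{lem:step}, it is enough to treat one of them.
Let $\delta$ denote the total degree in $y$ and $z$. We use induction on
$\delta(P)+\delta(Q)$, and may assume that $\delta(P)\leq\delta(Q)$. Note
that the nonzero coefficients of a homogeneous element of $L[y,z]$ are
monomials in $x$, and hence are units of $L$.

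If $\delta(Q)=1$, then $(y,P)$ or $(z,P)$ is a homogeneous pair. Since
$y$ is accessible, so are $z$ and $P$ by Lemma~\ref{lem:step}.

Assume that $\delta(Q)>1$. By the theorem of Jung and van der Kulk over
$\C(x)$ (cf.~\cite[Lemma 6.1]{mdeg}), we have $\delta(Q-cP^e)<\delta(Q)$
for some $c\in\C(x)$ and $e\geq1$. Here, $c$ is the quotient of a
coefficient of $Q$ by the corresponding coefficient of $P^e$. So $c$ is a
unit of $L$, and $Q-cP^e$ is homogeneous. The induction hypothesis
applies to $(P,Q-cP^e)$, and shows that $P$ is accessible.

Now, let $P$ and $p$ be as in the proposition, and take a tame
automorphism $(f,g,h)$ satisfying (\ref{eq:access}). For $0\leq i<m$,
choose $T_i\in\C[f^{\pm1},g]$ with $T_i^{\w}=x^ip$. For large $l$, the
element $f^lT_i$ belongs to $\C[f,g]$ and has larger degree than $h$.
Then, $h+f^lT_i$ is a tame coordinate with initial form $x^{ml+i}p$.
\end{proof}

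This completes the proof of Theorem~\ref{thm:tame}.

\section{Indeterminacy loci}\label{sect:indet}

We prove Corollary~\ref{cor:indet}. In this section, $\w=(1,1,1)$.

The tame automorphism $(x+y^2,y,z+x^2)$ has a single indeterminacy point,
which a linear change of variables moves to any given point. If $(f,g,h)$
is an automorphism and $N$ is large, then the indeterminacy locus of
$(f,g,h+f^N)$ is the curve $f^{\w}=0$. By Theorems~\ref{thm:main} and
\ref{thm:tame}, all the sets listed in the corollary therefore occur.

Conversely, let $F=(f_1,f_2,f_3)$ have maximal degree $d\geq2$, and let
$v_i$ be the degree $d$ part of $f_i$. After an invertible linear change
of the components, we may assume that the nonzero $v_i$ come first and
are linearly independent. Let $D$ be the irreducible derivation obtained
from $(\partial/\partial f_3)^{\w}$, and write $B=\ker D=\C[b_1,b_2]$.
Then, $v_1$ and $v_2$ belong to $B$.

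We claim that $v_3$ also belongs to $B$. If $v_3\neq0$, then $v_1$ and
$v_2$ are linearly independent forms of the same degree, and hence are
algebraically independent. Since $F$ is not affine, $v_1,v_2,v_3$ are
algebraically dependent by \cite[Theorem 3.3]{mdeg}. The claim follows,
because $B$ is algebraically closed in $A$.

Let $q$ be the greatest common divisor of $v_1,v_2,v_3$. Then, $q$ and
the $v_i/q$ belong to $B$. The $v_i/q$ are homogeneous and have no common
factor, so they have no common zero in $\Spec B$ outside the origin. If
$q$ is constant, then $Z(F)$ is defined by $b_1=b_2=0$. This is a point
by Lemma~\ref{lem:point}, applied with the cylindrical form $p=v_1$.

Assume that $q$ is not constant. Then, $qB$ and $(v_1,v_2,v_3)B$ have the
same radical. In particular, $Z(F)$ is the curve $q=0$. Each $v_i$
belongs to the radical ideal $I(D)$ by Theorem~\ref{thm:main} and
Proposition~\ref{prop:slice}. Hence, $q$ belongs to $I(D)$, and is
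cylindrical. This proves (i). If $F$ is tame, then $D$ kills a coordinate
by Proposition~\ref{prop:propagate}. So $q$ satisfies condition (b) of
Theorem~\ref{thm:tame}, and hence condition (c). This proves (ii).

\end{document}
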